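\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rQ}{\mathrm{Q}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Disc}{\mathcal{D}\mathrm{isc}}
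\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\Pn}{\mathrm{Pn}}
\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\Quad}{\mathrm{Quad}}
\newcommand{\Ret}{\mathrm{Ret}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\defterm}[1]{\textbf{\emph{#1}}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
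\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem*{remarknonum}{Remark}

\begin{document}
\title{Embedding calculus for diffeomorphisms and the fiber of the cyclotomic trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fiber of the embedding calculus approximation to the diffeomorphism group of a compact oriented manifold of even dimension at least $8$. The answer holds integrally and in all degrees. It is built from the quadratic $L$-theory of the fundamental group and the fiber of the cyclotomic trace of its group ring. In particular, the loop space of the Disc-structure space of Krannich and Kupers depends only on the fundamental group and on the dimension modulo $4$. The proof rests on a vanishing theorem for invariants which lift along an assembly map.
\end{abstract}
\maketitle

\section*{Introduction}

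\subsection*{The Disc-structure space}

Embedding calculus \cite{WeissI,BW} approximates a space of embeddings $\Emb(P,M)$ by a space $T_\infty\Emb(P,M)$ of compatible maps between framed configuration spaces. By the theorems of Goodwillie, Klein and Weiss \cite{GK,GoW} nothing is lost when the handle codimension is at least $3$. Diffeomorphisms lie outside this range. For a compact smooth $d$-manifold $M$ the loss is measured by
\[\cF(M)=\fib_{\mathrm{id}}\big(\Diff_\partial(M)\longrightarrow T_\infty\Emb_\partial(M,M)\big).\]
This is the loop space of the \emph{Disc-structure space} $S^{\Disc}_\partial(M)$ of Krannich and Kupers \cite{KK}, the moduli space of manifolds with the same framed configuration spaces as $M$. They proved three results about it:
\begin{itemize}
\item For $d\geq 5$ it depends only on the tangential $2$-type of $M$.
\item For $d\geq 8$ it is an infinite loop space.
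\item For spin manifolds with $d\geq 5$ it is not contractible.
\end{itemize}
These results leave open the problem of identifying the space, even for a disc. We solve this problem, up to the set of path components, for oriented manifolds of even dimension $d\geq 8$.

\subsection*{The computation}

For a group $\pi$ let $\bK^\inv(\Z\pi)$ be the fiber of the cyclotomic trace $\bK(\Z\pi)\to\TC(\Z\pi)$, and let $\bL(\Z\pi)$ be the quadratic $L$-theory spectrum with projective decoration. In Section \ref{sect:K} we use Grothendieck--Witt theory to define a spectrum $\GW^\inv_n(B\pi)$, and a $C_2$-action on $\bK^\inv(\Z\pi)$ which covers the duality action on $K$-theory.

\begin{maintheorem}[Theorems \ref{thm:GWinv} and \ref{thm:main}]\label{mainA}
Let $M$ be a compact connected oriented smooth manifold of dimension $2n\geq 8$ with fundamental group $\pi$. Then
\[\cF(M)\simeq\Omega^{\infty+2}\GW^\inv_n(B\pi),\]
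and there is a fiber sequence of spectra
\[\bK^\inv(\Z\pi)_{hC_2}\longrightarrow\GW^\inv_n(B\pi)\longrightarrow\Sigma^{-2n}\bL(\Z\pi).\]
\end{maintheorem}

There is no stable range in this statement and no hypothesis on $\pi$.

\begin{maincorollary}\label{mainB}
Let $M$ be as in Theorem \ref{mainA} and put $d=2n$.
\begin{enumerate}
\item The homotopy type of $\cF(M)$ depends only on $\pi$ and on $d$ modulo $4$.
\item For every $i\geq 1$ there is an isomorphism
\[\pi_i\cF(M)[\tfrac12]\cong L_{d+i+2}(\Z\pi)[\tfrac12]\oplus K^\inv_{i+2}(\Z\pi)[\tfrac12]_{C_2}.\]
\item The group $\pi_i\cF(M)$ is infinite whenever $4$ divides $d+i+2$. In particular, embedding calculus does not converge for $\Diff_\partial(M)$.
\end{enumerate}
\end{maincorollary}

\begin{remarknonum}
We do not treat odd dimensions, non-orientable manifolds or $\pi_0S^{\Disc}_\partial(M)$. We also do not compare our involution on $\bK^\inv$ with the one coming from real topological cyclic homology.
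\end{remarknonum}

\subsection*{Lifts along the assembly map}

Our method has a parallel in the work of Naef and Safronov \cite{NaefSafronov}. They show that configurations of two points determine the Dennis trace of the simple homotopy type. The reason is that the diagonal lifts an invariant along the assembly map, and that such a lift can be controlled on the open stars of a triangulation. We follow them in using open stars and the Pontryagin--Thom collapse along the diagonal, and we treat all configurations at once.

Let $X_U$ be the complement of a finite union of discs $U$ in a manifold. The space $\cF(M)$ is a limit over $U$ of diffeomorphism groups of such complements. Suppose that an invariant $G$ has the property that $\Sigma^\infty_+X_U\otimes G(X_U)\to G(X_U)$ admits a natural section. An argument with open stars shows that the limit of $G$ vanishes (Theorem \ref{thm:assembled} and Proposition \ref{prop:vanishing}). We use this, and a polynomial version of it, twice:
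\begin{itemize}
\item Evaluation of loops provides such sections for $\THH$ and its orbits under finite groups. So the limit of $\TC(X_U)$ vanishes, and the limit of Waldhausen's $\bA(X_U)$ is $\bK^\inv(\Z\pi)$.
\item The diagonal provides such a section for the surgery kernel of a manifold over $X_U$, and hence for any reduced polynomial functor of the kernel. We show that the difference between self-embeddings and isometries of the kernel is built from functors of this kind. So it disappears in the limit.
\end{itemize}
A theorem of Galatius and Randal-Williams \cite{GRW} then allows us to pass from self-embeddings to diffeomorphisms.

\subsection*{Related work}

Several other ingredients have precedents:
\begin{itemize}
\item The comparison of diffeomorphisms with self-embeddings of manifolds of large genus is due to Weiss \cite{WeissP}, and its delooping to Kupers \cite{Kupers}. Combined with \cite{GRW}, it underlies the rational computations for discs in \cite{KuRW,KrRW}. For solid tori see \cite{LFME}, where trace methods are also used.
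\item The expectation that embedding calculus is related to diffeomorphisms as trace invariants are related to $K$-theory is not ours. See \cite{RWICM} for the rational picture for discs and \cite{NaefSafronov} for the Dennis trace.
\item Our vanishing theorem is a relative of the contractibility of the Ran space \cite{BD}. In characteristic zero, Corti\~nas \cite{Cortinas} described the fiber of the Chern character as a limit of $K$-theory spectra, using the infinitesimal site.
\end{itemize}

\section{A vanishing theorem}\label{sect:vanishing}

In this section we give criteria for a limit over punctured manifolds to be trivial. We work with $\infty$-categories, and write $\cS$ for spaces and $\Sp$ for spectra. For a local system $\cL\in\Sp^X$ we write $p_\sharp\cL$ or $\C(X;\cL)$ for its colimit. Without coefficients $\C(X)$ denotes integral chains.

\subsection{Punctured manifolds}

Let $Y$ be a compact connected oriented smooth manifold of dimension $e\geq 3$ with nonempty boundary, and let $\pi=\pi_1Y$. Let $\cD$ be the poset of submanifolds $U\subset Y$ which are the disjoint union of a closed collar of $\partial Y$ and finitely many closed $e$-discs. Here $U<U'$ if $U$ lies in the interior of $U'$. This poset is contractible. Let $\cD_k\subset\cD$ consist of those $U$ with at most $k$ discs. Let $X_U$ be the closure of $Y\setminus U$. The inclusion $X_U\to Y$ is $2$-connected.

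By a \defterm{presheaf} on $\cD$ we mean a functor $E$ on $\cD^\op$ which inverts isotopy equivalences. Put
\[T_kE=\lim_{\cD_k^\op}E,\qquad T_\infty E=\lim_{\cD^\op}E=\lim_kT_kE.\]
For an open set $O\supset\partial Y$ let $T_kE(O)$ be the limit over those $U$ contained in $O$.

A diagram $(O_a)$ of such open sets, indexed by a poset, is a \defterm{complete Weiss $k$-cover} if the subposet $\{a: T\subset O_a\}$ is contractible for every finite set $T$ of at most $k$ points. We allow $k=\infty$. For such a cover
\begin{equation}\label{eq:descent}
T_kE\simeq\lim_aT_kE(O_a).
\end{equation}
This is a standard consequence of \cite[Theorem A.3.1]{HA} applied to configuration spaces; see \cite{BW,KnK}.

\subsection{Open stars}

We will replace $\cD$ by finite posets.

\begin{lm}\label{lm:model}
For every $N\geq1$ there are disjoint closed discs $D_0,\dots,D_N$ in the interior of $Y$, a triangulation of $Y$ with vertex set $V_N$, and an order-preserving map $I\mapsto U_I$ from $\cI_N=\{I\subset V_N:|I|\leq N\}$ to $\cD$, such that:
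\begin{enumerate}
\item $U_I$ has at most $|I|$ discs, and its interior contains the stars of all $v\in I$.
\item The set $S(I)=\{j:D_j\cap U_I=\varnothing\}$ is nonempty.
\end{enumerate}
\end{lm}
\begin{proof}
Fix the discs $D_j$ and a metric which is a product near $\partial Y$. By a ball of radius $a$ we mean either a closed metric ball in the interior or the collar of width $a$. Two small intersecting balls of radii $a$ and $b$ lie in a ball of radius at most $3(a+b)$.

Take a triangulation of mesh $\varepsilon$, and let $U_\varnothing$ be the collar of width $\varepsilon$. Define $U_I$ by induction on $|I|$. Start with slight enlargements of the balls of all $U_{I'}$ with $I'\subsetneq I$, together with small balls around the stars of the $v\in I$. Merge intersecting balls until they are disjoint. The number of mergers is bounded in terms of $N$, so all radii are at most $C\varepsilon$ for a constant $C=C(N)$.

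Every disc of $U_I$ contains a vertex of $I$, which gives (1). If $\varepsilon$ is small, every disc of $U_I$ meets at most one $D_j$ and the collar meets none, which gives (2).
\end{proof}

Fix these data for every $N$. Put $\cI=\coprod_N\cI_N$ and $X_I=X_{U_I}$. For any subset $I\subset V_N$ let $Y_I\subset Y$ be the subcomplex of simplices with no vertex in $I$. It is the complement of the open stars of the $v\in I$, so $X_I\subset Y_I$ for $I\in\cI_N$.

For a functor $G\colon\cI^\op\to\Sp$ and $k\leq N$, let $\Gamma^N_kG$ be its limit over the $I\in\cI_N$ with $|I|\leq k$.

\begin{defn}
The functor $G$ is \defterm{null} if for all $i$ and $k$ there is $k'\geq k$ such that $\pi_i\Gamma^N_{k'}G\to\pi_i\Gamma^N_kG$ is zero for all $N\geq k'$. A presheaf $E$ is null if $I\mapsto E(U_I)$ is null.
\end{defn}

Null functors are closed under shifts, retracts and extensions. The functor $\Gamma_k^N$ lowers connectivity by at most $k$, since the indexing poset has a $k$-dimensional nerve. So null functors are also closed under \defterm{approximation}: if $G$ admits an $m$-connected map to a null functor for every $m$, then $G$ is null.

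\begin{prop}\label{prop:vanishing}
If $E$ is a null presheaf of spectra, then $T_\infty E=0$.
\end{prop}
\begin{proof}
Fix $i$ and $k$ and put $l=k(e+1)$. Choose $N\geq l$ such that $\pi_i\Gamma^N_NE\to\pi_i\Gamma^N_lE$ is zero. Let $O_I\subset U_I$ be the union of the interior of $U_\varnothing$ and the open stars of the $v\in I$.

We claim that the $O_I$ with $|I|\leq l$ form a complete Weiss $k$-cover. Let $T$ have at most $k$ points, and let $I_T$ be the set of vertices whose open star meets $T$. Then $|I_T|\leq l$. The map $I\mapsto I\cap I_T$ deforms the poset $\{I:T\subset O_I\}$ onto a subposet with greatest element $I_T$, which proves the claim.

By \eqref{eq:descent} the map $T_NE\to T_kE$ factors as
\[T_NE\longrightarrow\Gamma^N_NE\longrightarrow\Gamma^N_lE\longrightarrow\lim_{|I|\leq l}T_kE(O_I)\simeq T_kE.\]
So every tower $\{\pi_iT_kE\}_k$ is pro-zero, and the Milnor sequence finishes the proof.
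\end{proof}

\subsection{Assembled functors}

We say that $\Psi\colon\cS\to\Sp$ has \defterm{order at most $r$} if it preserves sifted colimits, $\Psi(\varnothing)=0$, and $\Psi(T)\simeq\colim_{T'\subset T,\,|T'|\leq r}\Psi(T')$ for every finite set $T$. For $r=1$ these are the functors $X\mapsto\Sigma^\infty_+X\otimes\Psi(\pt)$, that is, the sources of assembly maps.

\begin{defn}
A functor $G\colon\cI^\op\to\Sp$ is \defterm{assembled} if there are an integer $r$ and a functor $\widetilde G\colon\cI^\op\times\cS\to\Sp$, of order at most $r$ in the second variable, such that $G(I)=\widetilde G(I,\pt)$ and the map $\widetilde G(I,X_I)\to G(I)$ has a section natural in $I$.
\end{defn}

\begin{example}\label{ex:homology}
For $\cL\in\Sp^X$ the unit $\cL\to p^*p_\sharp\cL$ induces a section
\begin{equation}\label{eq:coaction}
p_\sharp\cL\longrightarrow\Sigma^\infty_+X\otimes p_\sharp\cL
\end{equation}
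of the projection. It is the coaction given by the diagonal of $X$, and it is natural in the pair $(X,\cL)$. So $I\mapsto\C(X_I;\cL_I)$ is assembled for every functorial family of local systems $\cL_I$.
\end{example}

\begin{example}\label{ex:loops}
Let $Z$ be a space, $H\subset O(2)$ a finite subgroup and $C$ a spectrum with an $H$-action. Write $L$ for the free loop space. Then $I\mapsto(C\otimes\Sigma^\infty_+L(Z\times X_I))_{hH}$ is assembled. Indeed, choose an $H$-orbit $T\subset S^1$ and put
\[\widetilde G(I,X)=\big(C\otimes\Sigma^\infty_+L(Z\times X_I)\otimes\Sigma^\infty_+X^T\big)_{hH}.\]
The section is given by evaluating a loop on $T$.
\end{example}

To show that assembled functors are null we need a notion of degree. Let $\Phi$ be a contravariant functor from all subsets of $V_N$ to spectra, and put
\[R_a\Phi(I)=\lim_{I_0\subset I,\,|I_0|\leq a}\Phi(I_0).\]
We say that $\Phi$ has \defterm{degree at most $a$} if $\Phi\simeq R_a\Phi$. In that case $\Gamma^N_a\Phi\simeq\Phi(V_N)$. The condition involves only finite limits, so it is preserved by colimits.

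Filtering by the $R_a$, we see that $\Phi$ has degree at most $a$ exactly when it is a finite extension of functors $[I_0\subset I]\,C$ with $|I_0|\leq a$. This symbol denotes the functor with value $C$ if $I_0\subset I$ and $0$ otherwise. The same holds in two variables, and $[I_0\subset I][I_0'\subset I]=[I_0\cup I_0'\subset I]$. Hence:
\begin{itemize}
\item[$(*)$] If $\Phi(I,I')$ has degree at most $a$ in $I$ and at most $b$ in $I'$, then $\Phi(I,I)$ has degree at most $a+b$.
\end{itemize}

\begin{thm}\label{thm:assembled}
Every assembled functor is null.
\end{thm}
\begin{proof}
Put $c=r(e+1)$. We first show that $I\mapsto\Psi(Y_I)$ has degree at most $c$ if $\Psi$ has order at most $r$. Order the vertices and view $Y_I$ as a simplicial set. Since $\Psi$ preserves realizations, it suffices to treat the set $(Y_I)_q$ of $q$-simplices. The functor $\Psi((Y_I)_q)$ is a finite extension of functors $[T'\subset(Y_I)_q]\,C$ with $|T'|\leq r$. Each of these depends only on the intersection of $I$ with the set of vertices of $T'$. That set has at most $c$ elements, which proves the claim.

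Since $X_I\subset Y_I$, the functor $G$ is a retract of $G'(I)=\widetilde G(I,Y_I)$. For $N\geq k+c$ and any $I\subset V_N$ put
\[\Phi(I)=\lim_{I_0\subset I,\,|I_0|\leq k}\widetilde G(I_0,Y_I).\]
By $(*)$ this functor has degree at most $k+c$. The natural map $G'(I)\to\Phi(I)$ is an equivalence for $|I|\leq k$. So $\Gamma^N_{k+c}G'\to\Gamma^N_kG'$ factors through $\Gamma^N_{k+c}\Phi\simeq\Phi(V_N)$. This spectrum is zero because $Y_{V_N}$ is empty.
\end{proof}

\subsection{From homology to homotopy}

\begin{prop}\label{prop:unstable}
Let $F$ be a presheaf of pointed connected nilpotent spaces whose reduced chains $\widetilde\C(F)$ are null. Then $T_\infty F$ is contractible.
\end{prop}
\begin{proof}
We claim that if $G$ is a null functor to $1$-connective $\Z$-modules, then $\widetilde\C(\Omega^\infty G)$ is null. On $1$-connective spectra the Goodwillie tower of $\Sigma^\infty\Omega^\infty$ converges and has $j$-connective layers $(G^{\otimes j})_{h\Sigma_j}$, see \cite{Kuhn}. By approximation it suffices to show that $D_jG=\Z\otimes(G^{\otimes j})_{h\Sigma_j}$ is null for $j\geq1$.

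By $(*)$ the functor $D_jR_{k'}G$ has degree at most $jk'$. So for $k\leq k'$ and $N\geq jk'$ the restriction map factors as
\[\Gamma^N_{jk'}D_jG\longrightarrow D_j\Gamma^N_{k'}G\longrightarrow D_j\Gamma^N_kG\longrightarrow\Gamma^N_kD_jG.\]
Fix $m\geq0$. The $\Z$-module $\tau_{\leq m}\Gamma^N_kG$ is concentrated in degrees $[-k,m]$. The ring $\Z$ has global dimension one, so a map to this module vanishes after precomposition with two maps which are zero on homotopy groups in degrees $[-k-1,m]$. Thus for some $k'$ independent of $N$ the map $\Gamma^N_{k'}G\to\Gamma^N_kG$ factors through an $m$-connected spectrum. The middle map above is then zero on $\pi_i$ for $i\leq m$. This proves the claim.

Write $\widetilde\Z=\Omega^\infty\widetilde\C$. By the claim, induction and Proposition \ref{prop:vanishing}, the space $T_\infty\widetilde\Z^qF$ is contractible for all $q\geq1$. A nilpotent space is naturally the totalization of $\widetilde\Z^{\bullet+1}F$ by \cite{BK}, and $T_\infty$ commutes with limits.
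\end{proof}

\section{\texorpdfstring{$K$}{K}-theory of punctured manifolds}\label{sect:K}

In this section we compute the limits of $A$-theory and of Grothendieck--Witt theory. The spaces $X$ and $Z$ are connected and, to avoid questions of size, countable.

\subsection{The cyclotomic trace}

We write $\bA(X)$, $\THH(X)$ and $\TC(X)$ for the connective $K$-theory, the topological Hochschild homology and the integral topological cyclic homology of the category $(\Sp^X)^\omega$ of compact objects. Let $\bK^\inv(X)$ be the fiber of $\bA(X)\to\TC(X)$. We use the following results.
\begin{itemize}
\item There is a natural $S^1$-equivariant equivalence $\THH(X)\simeq\Sigma^\infty_+LX$, and $\TC$ is the fiber of a natural map $\THH^{hS^1}\to\prod_p(\THH^{tC_p})^{hS^1}$ \cite{NikolausScholze}.
\item The natural map $\bK^\inv(X)\to\bK^\inv(\Z\pi_1X)$ is an equivalence \cite{DGM}.
\item After completion at a prime, $\TC(X)$ is the fiber of a natural map
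\begin{equation}\label{eq:BHM}
\Sigma(\Sigma^\infty_+LX)_{hS^1}\oplus\Sigma^\infty_+LX\longrightarrow\Sigma^\infty_+LX,
\end{equation}
see \cite[Theorem 5.17]{BHM} and \cite[Section IV.3]{NikolausScholze}.
\end{itemize}

\begin{prop}\label{prop:TC}
For every $Z$ we have $T_\infty\TC(Z\times X_U)=0$. Consequently, $T_\infty\bA(Z\times X_U)\simeq\bK^\inv(Z\times Y)$.
\end{prop}
\begin{proof}
By Example \ref{ex:loops}, Theorem \ref{thm:assembled} and Proposition \ref{prop:vanishing}, the functor $T_\infty$ kills $\THH(Z\times X_U)$ and its $C_p$-orbits. It commutes with homotopy fixed points, so it also kills $\THH^{tC_p}$, and hence $\TC$. The presheaf $\bK^\inv(Z\times X_U)$ is constant with value $\bK^\inv(Z\times Y)$.
\end{proof}

\subsection{The involution}

Let $n$ be an integer, $\Delta\colon X\to X\times X$ the diagonal and $\mathrm{sgn}$ the sign representation of $C_2$. We equip $(\Sp^X)^\omega$ with the quadratic Poincar\'e structure
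\[\rQ_n(E)=\big(\mathbf{Hom}_{\Sp^{X\times X}}(E\boxtimes E,\Delta_\sharp\bS_X)\otimes\bS^{n-n\cdot\mathrm{sgn}}\big)_{hC_2}.\]
Up to a shift this is the structure of \cite[I, Section 4.4]{CDH}. Its duality is Costenoble--Waner duality, and it is functorial for pushforward in $X$. By the main theorem of \cite[II]{CDH} there is a natural fiber sequence
\begin{equation}\label{eq:fundamental}
\bA(X)_{hC_2}\longrightarrow\GW_n(X)\longrightarrow\bL_n(X),
\end{equation}
and a natural map $\GW_n(X)\to\bA(X)^{hC_2}$ which restricts to the norm. Quadratic $L$-theory of a connective ring depends only on $\pi_0$ \cite[III, Section 1.2]{CDH}. So $\bL_n(X)\simeq\Sigma^{-2n}\bL(\Z\pi_1X)$.

Take $Y=D^3$ in Proposition \ref{prop:TC}. The duality action on $\bA$ then induces natural $C_2$-actions on $\bK^\inv(Z)$ and on $\TC(Z)$, for which $\bK^\inv\to\bA\to\TC$ is an equivariant fiber sequence. The case $Z=B\pi$ gives the action in Theorem \ref{mainA}.

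Homotopy orbits need not commute with $T_\infty$, so the next statement requires an argument.

\begin{prop}\label{prop:orbits}
For every $Y$ and $Z$ we have $T_\infty\big(\TC(Z\times X_U)_{hC_2}\big)=0$.
\end{prop}
\begin{proof}
Write $\Theta=\TC(Z\times X_U)$. Since $T_\infty\Theta^{hC_2}=0$, the spectrum in question is a shift of $T_\infty\Theta^{tC_2}$. The Tate construction depends only on the $2$-completion of $\Theta$, which is $(-1)$-connective by \eqref{eq:BHM}. It is therefore $2$-complete \cite[Lemma I.2.9]{NikolausScholze}, and it suffices to show that $\Theta_{hC_2}/2$ is null. Using the Postnikov tower of $\bS/2$ and approximation, we reduce to showing that $\bF_2\otimes\Theta_{hC_2}$ is null.

For the rest of the proof chains have coefficients in $\bF_2$. We call a functor on spaces null if it is null when evaluated on $Z\times X_I$.

\emph{Step 1: passing to modules.} Let $\Psi$ be the cofiber of the assembly map of the functor $\bF_2\otimes\TC(-)$. It inherits the $C_2$-action. The orbits of the source of the assembly map are null by Example \ref{ex:homology}, so we have to treat $\Psi_{hC_2}$.

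Put $\overline L(X)=\C(LX,X)$. This functor corepresents $F\mapsto\fib(F(S^1)\to F(\pt))$ among functors from spaces to $\bF_2$-modules. So it is compact, and its endomorphisms are given by the right action of $R=\C(\Lambda)$, where $\Lambda$ is the monoid of maps $z\mapsto az^m$ of the circle with $m\neq0$. It follows that $P\mapsto\overline L\otimes_RP$ embeds left $R$-modules fully faithfully into functors, preserving colimits.

By \eqref{eq:BHM} the functor $\Psi$ is a finite extension of shifts of $\overline L$ and $\overline L_{hS^1}$. So it corresponds to an almost perfect module, that is, a bounded below module with finitely many cells in each dimension. Homotopy orbits under $C_2$ preserve this property. Thus $\Psi_{hC_2}=\overline L\otimes_RP$ with $P$ almost perfect. By approximation we may replace $P$ by a truncation $\tau_{\leq t}P$.

\emph{Step 2: finitely many primes.} Write $R=\bigoplus_{m\geq1}R_m$, where $R_m$ comes from the maps of degree $\pm m$. In particular $R_1=\C(O(2))$. For a finite set of primes containing $2$, let $\Pi$ be the monoid it generates and put $R'=\bigoplus_{m\in\Pi}R_m$. A map of the circle of odd degree is an $\bF_2$-equivalence. So $R$ is a free right $R'$-module on the maps $z^m$ with $m\geq 1$ prime to $\Pi$, and induction from $R'$ commutes with truncation.

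The module $\tau_{\leq t}P$ is a truncation of a perfect module, and every perfect module is induced from some $R'$. Hence $\tau_{\leq t}P=R\otimes_{R'}P'$ for some $R'$ and $P'$. We have to treat $\overline L\otimes_{R'}P'$.

\emph{Step 3: a Koszul filtration.} The left $R_1$-module $R_m$ is free on $z^m$. So multiplication $R_m\otimes_{R_1}R_{m'}\to R_{mm'}$ is an equivalence. Compute $\overline L\otimes_{R'}P'$ by the bar construction relative to $R_1$, and filter it by the product $m$ of the degrees of the middle terms. The $m$-th graded piece is
\[(\overline L\otimes_{R_1}R_m\otimes_{R_1}P')\otimes_{\bF_2}(\bF_2\otimes_{\bF_2[\Pi]}\bF_2)_m.\]
Here $\bF_2[\Pi]$ is a polynomial ring on finitely many variables, which act on $\bF_2$ by zero. So the second factor is finite-dimensional and vanishes unless $m$ is squarefree. Thus $\overline L\otimes_{R'}P'$ is a finite extension of functors $(C\otimes_{\bF_2}\overline L)_{hO(2)}$, where $C$ is an $\bF_2$-module with an $O(2)$-action.

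\emph{Step 4: a finite subgroup.} Let $H=O(1)\times O(1)$. The circle bundle $BH\to BO(2)$ is injective on $\bF_2$-cohomology, so its Euler class modulo $2$ vanishes. This means that $\C(O(2)/H)\to\bF_2$ has an equivariant section. Therefore $(C\otimes_{\bF_2}\overline L)_{hO(2)}$ is a retract of $(C\otimes_{\bF_2}\overline L)_{hH}$. The latter is null by Examples \ref{ex:homology} and \ref{ex:loops}.
\end{proof}

\subsection{Grothendieck--Witt theory}

\begin{defn}
We put $\GW_n^\inv(Z)=T_\infty\GW_n(Z\times X_U)$, where the limit is formed for $Y=D^3$.
\end{defn}

\begin{thm}\label{thm:GWinv}
There is a natural fiber sequence $\bK^\inv(Z)_{hC_2}\to\GW^\inv_n(Z)\to\bL_n(Z)$. For every $Y$ with fundamental group $\pi$ we have
\[T_\infty\GW_n(X_U)\simeq\GW_n^\inv(B\pi).\]
\end{thm}
\begin{proof}
First let $Y=D^3$. By \eqref{eq:fundamental} the cofiber of $\bK^\inv(Z\times X_U)_{hC_2}\to\GW_n(Z\times X_U)$ is an extension of $\bL_n(Z\times X_U)$ by $\TC(Z\times X_U)_{hC_2}$. The terms $\bK^\inv$ and $\bL_n$ are constant in $U$. So Proposition \ref{prop:orbits} gives the fiber sequence, together with a map from it to \eqref{eq:fundamental} for $Z$.

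It follows that $\GW^\inv_n$ inverts $2$-connected maps, and that the cofiber of $\GW_n^\inv\to\GW_n$ is $\TC_{hC_2}$. For general $Y$ we apply Proposition \ref{prop:orbits} again and get
\[T_\infty\GW_n(X_U)\simeq T_\infty\GW^\inv_n(X_U)\simeq\GW^\inv_n(B\pi).\qedhere\]
\end{proof}

\section{Polynomial coefficient systems}

In this section we show that fibrations over the space of quadratic forms do not affect the limit, provided that the homotopy groups of their fibers are polynomial functors of the underlying module.

\subsection{Quadratic forms}

For a space $X$ over $Y$ let $\Proj(X)\subset\Sp^X$ consist of the retracts of finite sums of objects $x_\sharp\bS$, where $x\colon\pt\to X$. The universal cover of $Y$ defines a local system $\Z\pi$ on $X$. For $E\in\Proj(X)$ we obtain a finitely generated projective $\Z\pi$-module
\[\overline E=p_\sharp(E\otimes\Z\pi).\]
For $X=X_U$ this identifies the homotopy category of $\Proj(X)$ with the category of such modules.

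\begin{defn}
Let $\Quad(X)$ be the space of objects $E\in\Proj(X)$ equipped with a nonsingular $(-1)^n$-quadratic form on $\overline E$, in the sense of \cite[Chapter 5]{Wall}. It is an $\mathbb{E}_\infty$-monoid under direct sum. We write $\Quad^\gp_0(X)$ for the unit component of its group completion.
\end{defn}

The spaces $X_U$ have no common point, so there is no natural way to stabilize by hyperbolic planes over $\cD$. The discs $D_j$ of Lemma \ref{lm:model} provide one over $\cI$. By a \defterm{stabilization} we mean an $\mathbb{E}_1$-map $\bN^{S(I)}\to\Quad(X_I)$, natural in $I$, which sends every generator to a hyperbolic plane.

Let $\cR$ be the poset of pairs $(I,g)$ with $I\in\cI$ and $g\in\bN^{S(I)}$, where $(I,g)\leq(I',g')$ if $I\supset I'$ and $g\leq g'$. For a functor $B$ on $\cR$ put $B_\infty(I)=\colim_gB(I,g)$.

Suppose $Z(I)$ is a natural family of spaces with a point $z$ and an action of $\bN^{S(I)}$. Its \defterm{associated diagram} on $\cR$ sends $(I,g)$ to the component of $g\cdot z$, with maps given by the action. Fix a stabilization and let $\Quad_\bullet$ be the diagram associated with $\Quad(X_I)$. Hyperbolic forms are cofinal and $S(I)$ is nonempty. So by the group completion theorem \cite{RWgp} the natural map
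\begin{equation}\label{eq:groupcompletion}
\Quad_\infty(I)\longrightarrow\Quad^\gp_0(X_I)
\end{equation}
is acyclic, that is, it induces an isomorphism on homology with all local coefficients.

\subsection{Negligible maps}

Let $B\colon\cR\to\cS$ be a diagram with a map to $\Quad_\bullet$. A \defterm{local system} on $B$ is a functor on its Grothendieck construction $\int B$. An object $b$ of $\int B$ determines $E_b\in\Proj(X_I)$. The modules $\overline E_b$ form a local system, in which stabilization acts by the inclusion of a summand.

\begin{defn}
A local system $A$ of abelian groups on $B$ is \defterm{polynomial} if $A_b=F_b(\overline E_b)$ for a functor $b\mapsto F_b$ on $\int B$ of the following kind. Each $F_b$ is a functor from finitely generated free $\Z\pi$-modules to abelian groups, $F_b(0)=0$, and the cross effects of $F_b$ vanish above some order $r$ independent of $b$.
\end{defn}

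We may equally use contravariant functors $F_b$, with stabilization acting through the projection onto a summand. Indeed, the form identifies $\overline E_b$ with its dual, and the inclusion of an orthogonal summand with the dual of the projection.

\begin{lm}\label{lm:polynomial}
Let $A$ be a polynomial local system and $\cL$ any local system of $\Z$-module spectra on $B$. Then $\C(B;\cL\otimes_\Z A)_\infty$ is assembled.
\end{lm}
\begin{proof}
Extend $F_b$ by sifted colimits to a functor $\mathrm{L}F_b$ from connective $\Z\pi$-modules to connective $\Z$-modules. Put
\[\widetilde G(I,X)=\colim_g\ \colim_{b\in B(I,g)}\cL_b\otimes_\Z\mathrm{L}F_b(\Sigma^\infty_+X\otimes\overline E_b).\]
For a finite set $T$ the group $F_b(\overline E_b^{\,T})$ is a sum of cross effects indexed by the nonempty subsets of $T$ with at most $r$ elements. So $\widetilde G$ has order at most $r$ in $X$.

The map \eqref{eq:coaction} for $E_b\otimes\Z\pi$ is a section $\overline E_b\to\Sigma^\infty_+X_I\otimes\overline E_b$ in connective $\Z\pi$-modules, natural on $\int B$. Applying $\mathrm{L}F_b$ to it gives the required section.
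\end{proof}

It is essential here that $E_b$ is a local system on $X_I$. A $\Z\pi$-module alone carries no such section.

\begin{defn}
A map $f\colon B'\to B$ of diagrams on $\cR$ is \defterm{negligible} if its fibers are connected and, for every local system $\cL$ of connective $\Z$-modules on $B$, the fiber of $\C(B';f^*\cL)_\infty\to\C(B;\cL)_\infty$ is null.
\end{defn}

Negligible maps are closed under composition. They are also closed under approximation: $f$ is negligible if for every $m$ it factors as an $m$-connected map followed by a negligible map.

\begin{prop}\label{prop:negligible}
Let $B$ be a diagram over $\Quad_\bullet$ and $f\colon B'\to B$ a map with connected fibers. Suppose that each homotopy group of the fibers is abelian and, as a local system on $B'$, is pulled back from a polynomial local system on $B$. Then $f$ is negligible.
\end{prop}
\begin{proof}
By the Moore--Postnikov tower we may assume that the fibers are $K(A_b,i)$ with $i\geq1$ and $A$ polynomial. The fiber in the definition is $\C(B;\cL\otimes_\Z C)_\infty$, where $C$ is the local system of reduced chains on the fibers of $f$. The homology groups of $C$ are $\widetilde\rH_q(K(A_b,i))$.

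The functor $\widetilde\rH_q(K(-,i))$ vanishes on $0$, and by the K\"unneth theorem its cross effects vanish above order $q$. A composite of functors of finite degree has finite degree, so these homology groups are polynomial local systems. Now apply Lemma \ref{lm:polynomial}, Theorem \ref{thm:assembled} and approximation to the Postnikov tower of $C$.
\end{proof}

\begin{prop}\label{prop:comparison}
Let $A$ be a presheaf of pointed connected nilpotent spaces with a pointed map to $\Quad^\gp_0(X_U)$. Suppose there are a negligible map $B\to\Quad_\bullet$ and a natural acyclic map $B_\infty(I)\to A(U_I)$ over $\Quad_0^\gp(X_I)$. Then
\[T_\infty\Omega A\simeq T_\infty\Omega\Quad^\gp_0(X_U).\]
\end{prop}
\begin{proof}
Let $F$ be the fiber of $A\to\Quad_0^\gp$. It is connected, because $B_\infty\to\Quad_0^\gp$ is surjective on $\pi_1$. It is nilpotent, because $A$ is.

Let $\cL$ be the local system on $\Quad_0^\gp$ of chains on the spaces of paths from the basepoint. The map $\C(A;\cL)\to\C(\Quad^\gp_0;\cL)$ is the augmentation $\C(F)\to\Z$. By acyclicity of $B_\infty\to A$ and of \eqref{eq:groupcompletion}, over $\cI$ this map is $\C(B;\cL)_\infty\to\C(\Quad_\bullet;\cL)_\infty$. So $\widetilde\C(F)$ is null, and $T_\infty F$ is contractible by Proposition \ref{prop:unstable}. We conclude using the fiber sequence $\Omega A\to\Omega\Quad_0^\gp\to F$.
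\end{proof}

\subsection{Comparison with Grothendieck--Witt theory}

\begin{prop}\label{prop:QuadGW}
For every $Y$ with fundamental group $\pi$ and every $n$ we have
\[T_\infty\Omega\Quad_0^\gp(X_U)\simeq\Omega^{\infty+1}\GW^\inv_n(B\pi).\]
\end{prop}
\begin{proof}
Let $\Pn(X)$ be the monoid of Poincar\'e objects for $\rQ_n$ whose underlying object lies in $\Proj(X)$. We use the weight theorem of Hebestreit and Steimle \cite{HS}. For a connective ring spectrum with a quadratic Poincar\'e structure whose duality preserves finitely generated projective modules, it identifies the Grothendieck--Witt space of perfect modules with the group completion of the monoid of projective Poincar\'e objects. So the natural map $\Pn(X_U)^\gp\to\Omega^\infty\GW_n(X_U)$ is an equivalence.

For $E\in\Proj(X_U)$ the spectrum $\rQ_n(E)$ is connective, and $\pi_0\rQ_n(E)$ is the group of $(-1)^n$-quadratic forms on $\overline E$. Nonsingularity can be checked on $\overline E$. We obtain a map of monoids $\Pn\to\Quad$ whose fibers are components of $\Omega^\infty\rQ_n(E)$.

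Choose a hyperbolic plane in each $\Pn(D_j)$. These define a natural map $\bN^{S(I)}\to\Pn(X_I)$, and hence a stabilization. The functors $\pi_i\rQ_n$ on the homotopy category of $\Proj(X_I)$ vanish on $0$ and have degree at most $2$. So the map of associated diagrams is negligible by Proposition \ref{prop:negligible}. The group completion theorem for $\Pn$ provides the remaining hypothesis of Proposition \ref{prop:comparison}, and Theorem \ref{thm:GWinv} finishes the proof.
\end{proof}

\section{Diffeomorphisms}

In this section we compare diffeomorphisms with quadratic forms and deduce the main results. From now on $n\geq4$, the dimension of $Y$ is $e=2n-2$, and $J=[-1,1]$.

\subsection{Cobordisms}

For a compact codimension zero submanifold $X\subset Y$ let $\theta_X\colon X\to BO(2n)$ classify $TX\oplus\bR^2$. A $\theta_X$-structure on a $2n$-manifold $W$ is a bundle map $TW\to TX\oplus\bR^2$. We denote its underlying map by $\ell\colon W\to X$.

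Let $\Cob(X)$ be the $\infty$-category whose objects are compact $(2n-1)$-dimensional $\theta_X$-manifolds with boundary $\partial(X\times J)$, and whose morphisms are $\theta_X$-cobordisms which are trivial along the boundary. It is functorial for inclusions $X\subset X'$, by extending with a trivial cobordism.

Let $\cM(X)$ be the monoid of those endomorphisms $W$ of $X\times J$ for which $\ell$ is $n$-connected. Let $\cG(X)\subset\cM(X)$ consist of the invertible ones, that is, the $h$-cobordisms. The points of these spaces are $\theta_X$-manifolds with boundary $\partial(X\times J^2)$, so both are $\mathbb{E}_2$-algebras. In particular, $B\cG(X)$ is a connected $H$-space.

\begin{lm}\label{lm:fiber}
There is an equivalence $\cF(Y\times J^2)\simeq T_\infty\Omega\cG(X_U)$.
\end{lm}
\begin{proof}
Put $M=Y\times J^2$. Let $O_U$ be the union of the interior of $U\times J^2$ in $M$ with the product of $Y$ and an open collar of $\partial J^2$. These sets form a complete Weiss $\infty$-cover of $M$, since those $U$ whose interior contains a given finite set form a cofiltered poset. They have handle dimension at most $2$ relative to $\partial M$, so embedding calculus converges for them \cite{GK,GoW}. By \eqref{eq:descent} we get $T_\infty\Emb_\partial(M,M)\simeq\lim_U\Emb_\partial(O_U,M)$. Isotopy extension then gives
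\[\cF(M)\simeq T_\infty\Diff_\partial(X_U\times J^2).\]

There is a natural fiber sequence $\Omega\cG(X)\to\Diff_\partial(X\times J^2)\to\mathrm{Str}(X)$, where $\mathrm{Str}(X)$ is the space of $\theta_X$-structures on $X\times J^2$ which are standard on the boundary. This is the space of sections, relative to $\partial X$, of a fibration over $X$ whose fibers are double loop spaces. Consider its fiberwise Postnikov tower. By Poincar\'e duality the layers of the resulting tower are naturally of the form $\Omega^\infty\Sigma^{j-e}\C(X;A_j)$ for local systems $A_j$. By Example \ref{ex:homology} the functor $T_\infty$ kills every layer. So $T_\infty\mathrm{Str}(X_U)$ is contractible.
\end{proof}

For a disc $D\subset X$ let $\sigma\in\cM(D)$ be $(D\times J^2)\#(S^n\times S^n)$, with a $\theta_D$-structure which is admissible in the sense of \cite{GRW}. This means that the structure on a tubular neighborhood of each of the two core spheres extends over $\bR^{2n}$. We use the same letter for the image of $\sigma$ in $\cM(X)$. Let $\MT\theta_X$ be the Thom spectrum of $-(TX\oplus\bR^2)$. The following is \cite[Theorem 1.5]{GRW} for the closed manifold $\partial(X\times J^2)$.

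\begin{thm}[Galatius--Randal-Williams]\label{thm:GRW}
For connected $X$ the Pontryagin--Thom construction induces an acyclic map
\[\colim\big(\cM(X)\xrightarrow{\sigma}\cM(X)\xrightarrow{\sigma}\cdots\big)\longrightarrow\Omega^\infty\MT\theta_X.\]
\end{thm}

\begin{lm}\label{lm:MT}
For $X=X_U$ the map from this telescope to $\Omega B\cM(X)$ is acyclic. Moreover, $T_\infty\Omega B\cM(X_U)$ is contractible.
\end{lm}
\begin{proof}
We first make the Pontryagin--Thom map natural in $X$. Embed cobordisms in $[0,t]\times Y\times J\times\bR^\infty$ so that they are standard outside $X$. Collapsing gives a loop in a space of sections over $X\times J$, with fiber $\Omega^\infty(\bS^{T_xX\oplus\bR^2}\otimes\MT\theta_X)$. Subtract the section given by the trivial cobordism, so that all sections vanish on the boundary. Then apply Poincar\'e duality and project $X$ to a point. The result is a natural map of monoids $\cM(X)\to\Omega^\infty\MT\theta_X$.

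Let $\sigma$ act by gluing at the incoming end. The map of Theorem \ref{thm:GRW} is equivariant for the action of $\cM(X)$ at the outgoing end, and the homotopy quotient of the telescope is contractible. So $\Omega^\infty\MT\theta_X\hq\cM(X)$ receives an acyclic map from a point, and is contractible. This says that $\Omega B\cM(X)\to\Omega^\infty\MT\theta_X$ is an equivalence, which proves the first claim. The second follows because $\MT\theta_{X_I}$ is assembled by Example \ref{ex:homology}.
\end{proof}

Let $\cA(X)$ be the basepoint component of
\[\Omega B\cM(X)\hq\cG(X)\simeq\fib\big(B\cG(X)\to B\cM(X)\big).\]
It is nilpotent, since $B\cG(X)$ is. By Lemmas \ref{lm:fiber} and \ref{lm:MT} we have
\begin{equation}\label{eq:FA}
\cF(Y\times J^2)\simeq T_\infty\Omega^2\cA(X_U).
\end{equation}

The elements $\sigma\in\cM(D_j)$ give a natural map of monoids $\bN^{S(I)}\to\prod_{j\in S(I)}\cM(D_j)\to\cM(X_I)$. Let $\cB$ be the diagram on $\cR$ associated with $\cM(X_I)\hq\cG(X_I)$. Homotopy quotients preserve acyclic maps. So by Lemma \ref{lm:MT} the natural map $\cB_\infty(I)\to\cA(X_I)$ is acyclic.

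\subsection{The surgery kernel}

For $W\in\cM(X)$ put
\[E_W=\Sigma^{-n}\fib(\ell_\sharp\bS_W\to\bS_X)\in\Sp^X.\]
This construction takes gluing along $X$ to direct sums, and commutes with pushforward along $X\subset X'$.

Let $X=X_U$. The $\theta_X$-structure gives an $n$-connected degree one normal map $W\to X\times J^2$ which is the identity on the boundary. By \cite[Lemma 2.3]{Wall} the $\Z\pi$-homology of $E_W$ is a finitely generated projective module in degree zero, the surgery kernel. Thus $E_W\in\Proj(X)$. Intersections and self-intersections define a nonsingular $(-1)^n$-quadratic form on $\overline E_W$ \cite[Theorem 5.2]{Wall}. It is additive under gluing, and it is a hyperbolic plane for $W=\sigma$.

We obtain a natural map of monoids $\cM(X)\to\Quad(X)$ which sends $\cG(X)$ to the contractible component of $0$. It induces a stabilization, and compatible maps $\cA\to\Quad_0^\gp$ and $\cB\to\Quad_\bullet$.

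\begin{thm}\label{thm:negligible}
The map $\cB\to\Quad_\bullet$ is negligible.
\end{thm}

Before giving the proof we deduce the main results.

\begin{thm}\label{thm:main}
Let $M$ be a compact connected oriented manifold of dimension $2n\geq8$ with fundamental group $\pi$. Then $\cF(M)\simeq\Omega^{\infty+2}\GW_n^\inv(B\pi)$.
\end{thm}
\begin{proof}
Choose a finite $2$-complex with a $2$-connected map to $M$. Since $2n-2\geq6$, it has a thickening $Y$ of dimension $2n-2$ whose stable tangent bundle is pulled back from $M$. Then $M$ and $Y\times J^2$ have the same tangential $2$-type, so $\cF(M)\simeq\cF(Y\times J^2)$ by \cite[Theorem A]{KK}.

By Theorem \ref{thm:negligible} we may apply Proposition \ref{prop:comparison} to $\cA$. Together with \eqref{eq:FA} and Proposition \ref{prop:QuadGW} this gives
\[\cF(Y\times J^2)\simeq T_\infty\Omega^2\cA(X_U)\simeq T_\infty\Omega^2\Quad_0^\gp(X_U)\simeq\Omega^{\infty+2}\GW_n^\inv(B\pi).\qedhere\]
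\end{proof}

\begin{proof}[Proof of Corollary \ref{mainB}]
Proposition \ref{prop:QuadGW} holds for a fixed $Y$ and all $n$, and its left-hand side depends only on the parity of $n$. This gives (1).

The forgetful map $\GW_n\to\bA$ induces a map $\GW^\inv_n\to\bK^\inv$ whose restriction to $\bK^\inv_{hC_2}$ is the transfer. The transfer is split injective after inverting $2$, which gives (2).

Finally, $L_{4j}(\Z)=\Z$ is a summand of $L_{4j}(\Z\pi)$, so the same splitting gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:negligible}}

We interpret $\cB$ in terms of self-embeddings (Step 1) and refine the embedding calculus tower to a tower of diagrams on $\cR$ (Step 2). We then compute its layers (Step 3) and apply Proposition \ref{prop:negligible} to its bottom stage (Step 4) and to the remaining stages (Step 5).

\subsubsection*{Step 1: self-embeddings}

Let $\cE(X)$ be the category of objects of $\Cob(X)$ under $X\times J$. For an object $W$ let $\partial_0W$ be the union of its incoming and side boundaries. By isotopy extension, $\Map_{\cE(X)}(W,W')$ is the space of embeddings $W\to W'$ relative to $\partial_0W$ equipped with a homotopy of $\theta_X$-structures. By definition, $\cB(I,g)$ is the component of the core of $\cE(X_I)$ containing the corresponding power of $\sigma$.

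We call the objects in these components \defterm{standard}. A standard object is obtained from a collar of $\partial_0W$ by attaching trivial $n$-handles, which form plumbed pairs of spheres. We need two facts about standard objects.
\begin{enumerate}
\item[(a)] A morphism which is an isomorphism on surgery kernels is invertible.
\item[(b)] Every isometry of $\overline E_W$ is induced by an automorphism of $W$.
\end{enumerate}
For (a), the complement of the embedding and both of its ends have fundamental group $\pi$ by general position. Its relative $\Z\pi$-homology vanishes by excision, so it is an $h$-cobordism.

For (b), the image of the standard hyperbolic basis is represented by framed immersed spheres compatible with the $\theta_X$-structure. By the Whitney trick they are regularly homotopic to disjoint plumbed pairs of embedded spheres \cite[Chapter 5]{Wall}. Joining them to the collar gives the embedding, and it is invertible by (a).

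\subsubsection*{Step 2: the tower}

Let $\Disc(X)\subset\cE(X)$ be the full subcategory on disjoint unions of the trivial cobordism with finitely many $2n$-discs. Let $k\geq1$ and $0\leq j\leq\infty$. We call a functor $F\colon\cE(X)^\op\to\cS$ \defterm{$(k,j)$-local} if:
\begin{enumerate}
\item It is right Kan extended from $\Disc(X)$.
\item For every $W$ and all $\theta_X$-discs $B_0,\dots,B_k$, the cube $T\mapsto F(W\sqcup\coprod_{t\in T}B_t)$ is cartesian.
\item For the analogous cubes with $k$ discs, the map from the initial vertex to the limit of the other vertices has $j$-truncated fibers.
\end{enumerate}
Each condition is orthogonality to a set of maps, so there is a localization onto the local functors. Let $P_{k,j}W$ be the localization of the functor represented by $W$. Let $\cE_{k,j}(X)$ be the full subcategory on these objects.

Conditions (1) and (2) say that $F$ is right Kan extended from the objects with at most $k$ discs \cite{WeissI,BW}. So $P_{k,\infty}W$ is the $k$-th approximation of embedding calculus. On objects with at most $k$ discs and for $k\geq 2$, the functor $P_{k,j}W$ is the fiberwise $j$-truncation of $P_{k,\infty}W\to P_{k-1,\infty}W$. Indeed, this truncation changes nothing on fewer than $k$ discs, so it is local, and it has the required universal property by orthogonality.

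We check that these localizations are natural on $\cR$. Let $f\colon\cE(X)\to\cE(X')$ be given by extension along $X\subset X'$, followed by gluing a cobordism at the incoming end. As $O$ runs over the disjoint unions of a collar and discs in $W$, the manifolds $fO$ form a complete Weiss $\infty$-cover of $fW$. So $f^*$ preserves (1). It preserves (2) and (3) because $f$ commutes with adding discs. Hence left Kan extension along $f$ descends to the localizations, and it sends $P_{k,j}W$ to $P_{k,j}fW$.

Taking the components of the standard objects in the cores of the categories $\cE_{k,j}(X_I)$, we obtain diagrams $\cB_{k,j}$ on $\cR$ and maps
\[\cB\longrightarrow\cB_{k,\infty}\longrightarrow\cdots\longrightarrow\cB_{k,j}\longrightarrow\cB_{k,j-1}\longrightarrow\cdots\longrightarrow\cB_{k-1,\infty}.\]

Let $\Ret(X)$ be the category of finite retractive spaces over $X$, and $u\colon\cE(X)\to\Ret(X)$ the forgetful functor. The first approximation to a space of embeddings is the space of bundle maps. With $\theta_X$-structures this becomes $P_{1,\infty}W=\Map_{\Ret(X)}(u(-),uW)$. So $u$ induces a fully faithful functor $\cE_{1,\infty}(X)\to\Ret(X)$.

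This functor is natural on $\cR$ as well. To see this, call a functor $F\colon\Ret(X)^\op\to\cS$ local if $u^*F$ is $(1,\infty)$-local. This class contains the representable functors and is preserved by restriction along gluing. So left Kan extension along $u$ descends to a natural functor between the localizations.

By (a), a morphism between standard objects is invertible once it is invertible in $\cE_{1,\infty}(X)$.

\subsubsection*{Step 3: the layers}

Let $W$ and $W'$ be standard and $k\geq2$. We use two estimates from \cite{GK,GoW}.
\begin{itemize}
\item The map from $\Map_{\cE}(W,W')$ to its $k$-th approximation is $(3-2n+(k+1)(n-2))$-connected.
\item The total fiber of the $k$-cube $T\mapsto\Conf_T(W')$ of ordered configuration spaces is $(k-1)(2n-2)$-connected.
\end{itemize}
Let $A_{k,j}(W')$ be the $j$-th homotopy group of this total fiber. It is a local system on the unordered configuration space of $W'$, hence a module over the wreath product $\pi\wr\Sigma_k$. It is functorial for embeddings and for gluing.

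By the classification of homogeneous functors \cite[Sections 8--10]{WeissI}, the fibers of
\begin{equation}\label{eq:layer}
\Map_{\cE_{k,j}}(W,W')\longrightarrow\Map_{\cE_{k,j-1}}(W,W')
\end{equation}
are spaces of sections of fibrations with fiber $K(A_{k,j}(W'),j)$ over the unordered configuration space of $k$ points in $W$. The sections are prescribed near the fat diagonal and near the configurations which meet $\partial_0W$.

For a retractive space $Z$ over $X$ and a $\pi\wr\Sigma_k$-module $A$ put
\[h^q(Z;A)=\rH^q_{\Sigma_k}\big(Z^k,\ \{\text{two coordinates agree, or one lies in }X\};\ A\big).\]
The obstruction to a fiber of \eqref{eq:layer} being nonempty lies in $h^{j+1}(W;A_{k,j}(W'))$. The homotopy groups of a nonempty fiber are
\begin{equation}\label{eq:homotopy}
\pi_i=h^{j-i}(W;A_{k,j}(W')).
\end{equation}

The functor $h^q(-;A)$ is homotopy invariant and vanishes on $Z=X$. For a wedge of retractive spaces it splits into summands indexed by the sets of wedge summands containing the $k$ coordinates. So its cross effects vanish above order $k$. The spaces obtained from $X$ by attaching trivial $n$-cells span a subcategory of $\Ret(X)$ whose homotopy category is that of finitely generated free $\Z\pi$-modules. We may therefore view $h^q(-;A)$ as a contravariant functor of degree at most $k$ on these modules. It vanishes for $q>kn$, since the pair is then relatively $kn$-dimensional and the action on the complement is free.

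Gluing acts on \eqref{eq:homotopy} by the map on coefficients, followed by extension by zero. Indeed, as functors of open subsets of $W$, the source is homogeneous of degree $k$ and the target is polynomial of degree at most $k$. A pointed map between such functors is determined by its effect on the total fibers for $k$ discs, where the statement holds by definition of $A_{k,j}$. For stabilization, extension by zero is induced by collapsing the new handles. It follows that
\begin{equation}\label{eq:system}
W\longmapsto h^{q}(W;A_{k,j}(W))
\end{equation}
is a polynomial local system on $\cB$.

A layer is trivial unless $j\geq(k-1)(2n-2)+1$. For $k\geq3$ this gives
\[j-kn\geq k(n-2)-2n+3\geq n-3\geq1.\]
So the fibers of \eqref{eq:layer} are nonempty and connected, with two \defterm{exceptional layers}. For $(k,j)=(2,2n)$ they are nonempty but may be disconnected, and for $(k,j)=(2,2n-1)$ they may be empty.

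Consequently, from the stage $(2,2n-1)$ onwards every morphism between standard objects is induced by an embedding. In particular, it is invertible once it is invertible in $\cE_{1,\infty}$, and $\cB\to\cB_{k,j}$ has connected fibers. From the stage $(2,2n)$ onwards $\cB\to\cB_{k,j}$ is an isomorphism on $\pi_1$.

\subsubsection*{Step 4: the bottom stage}

The functor $W\mapsto E_W$ factors through $\Ret(X)$. Let $\cB'\to\cB_{1,\infty}$ be the covering obtained by pulling back $\Quad(X)\to\Proj(X)^\simeq$ and taking the components hit by $\cB$. By (b) the map $\cB\to\cB'$ is surjective on $\pi_1$. From the stage $(2,2n-1)$ onwards it factors uniquely through $\cB_{k,j}$, since $\cB\to\cB_{k,j}$ has connected fibers. We replace $\cB_{1,\infty}$ by $\cB'$. Now the whole tower lies over $\Quad_\bullet$, and all its maps have connected fibers.

The loop space of a fiber of $\cB'\to\Quad_\bullet$ is the fiber of
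\[\Map_{\Ret(X)}(W,W)\longrightarrow\Map_{X/\cS/X}(W,\Omega^\infty_X\Sigma^\infty_XW)\]
over the unit. This map is bijective on components. Let $\Phi_W$ be the fiber of $W\to\Omega^\infty_X\Sigma^\infty_XW$. It is $(2n-2)$-connected by the Freudenthal theorem, and its homotopy groups are $\Z\pi$-modules functorial in $W$.

The pair $(W,X)$ has only $n$-cells. So the $i$-th homotopy group of the loop space above is
\[\rH^n(W,X;\pi_{n+i}\Phi_W)=\Hom_{\Z\pi}(\overline E_W,\pi_{n+i}\Phi_W),\]
and gluing again acts by the map on coefficients and extension by zero. In particular, $\cB'\to\Quad_\bullet$ has simply connected fibers. So these groups are pulled back from polynomial local systems on $\Quad_\bullet$, and $\cB'\to\Quad_\bullet$ is negligible by Proposition \ref{prop:negligible}.

\subsubsection*{Step 5: the remaining stages}

By \eqref{eq:homotopy}, the group $\pi_{i+1}$ of the fiber of $\cB_{k,j}\to\cB_{k,j-1}$ is \eqref{eq:system} with $q=j-i$. Suppose first that the layer is not exceptional. Then the fiber is simply connected, and $\cB\to\cB_{k,j-1}$ is an isomorphism on $\pi_1$. So $A_{k,j}$ descends to $\cB_{k,j-1}$, and Proposition \ref{prop:negligible} applies.

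For the exceptional layers we use the Pontryagin--Thom collapse along the diagonal, as in \cite[Section 4.2]{NaefSafronov}. It identifies the fiberwise unreduced suspension of $\Conf_2(W)\to W\times W$ with $\Delta_\sharp S^{TW}$. The fibers of this map are $(2n-2)$-connected, so their homotopy groups in degrees $j\leq2n$ are stable. The map $\ell$ is $n$-connected, so it is $(n-1)$-connected on path spaces. It follows that for $j\leq2n$ the $\theta_X$-structure gives an isomorphism
\[A_{2,j}(W)\cong\pi_{j+1}\big(\Delta_\sharp\bS^{TX\oplus\bR^2}\big)\]
of equivariant local systems on $X\times X$. So these coefficients depend only on $X$, and every self-embedding acts on them as the identity. In particular, \eqref{eq:system} is pulled back from a polynomial local system on $\Quad_\bullet$.

It remains to check that $\pi_1$ of the fiber, a group under composition, is $h^j(W;A_{2,j})$ with its additive structure. On objects with at most two discs, $P_{2,j}W\to P_{2,j-1}W$ is a gerbe with band $A_{2,j}$. Every endomorphism of this gerbe is induced by an embedding, so it is the identity on the band. Such endomorphisms are the translations by sections of $K(A_{2,j},j)$, and these compose by addition. Thus Proposition \ref{prop:negligible} applies to the exceptional layers too.

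By Step 3 the connectivity of $\cB_{k,\infty}\to\cB_{k,j}$ tends to infinity with $j$, and that of $\cB\to\cB_{k,\infty}$ tends to infinity with $k$. Both estimates are uniform on $\cR$. By composition and approximation, $\cB\to\cB'$ is negligible. Together with Step 4 this proves Theorem \ref{thm:negligible}. \qed

\end{document}
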